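\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\Kb}{\bar K}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\bG}{\mathbf G}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\J}{J^{\vee}}
\newcommand{\tpi}{\tilde\pi}
\newcommand{\eps}{\varepsilon}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Spec}{Spec}
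\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Carlitz multiple polylogarithms]{Frobenius splittings, quasi--shuffle algebras, and the relations among Carlitz multiple polylogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K=\F_q(\theta)$. We determine all algebraic relations over $\Kb$ among the values of Carlitz multiple polylogarithms at algebraic points of their standard polydiscs of convergence, in every weight and depth. The relations all come from the quasi--shuffle product and one family of telescoping identities.

These values span a polynomial algebra, for which we give generators. Using the Frobenius splittings behind Kuhn's classification of quasi--shuffle Hopf algebras, we identify its quotient by the Carlitz period with the quasi--shuffle algebra of a wedge of affine lines.

The lines generate the corresponding unipotent group separably. From this we also obtain all algebraic relations among the Taylor coefficients of the Anderson--Thakur deformations of these values.
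\end{abstract}

\maketitle

\section{Introduction}

\subsection{An overview}

Let $q$ be a power of a prime $p$, and let $K=\F_q(\theta)$, with $|\theta|=q$. Let $\C_\infty$ be the completed algebraic closure of $\F_q((1/\theta))$, and $\Kb\subset\C_\infty$ the algebraic closure of $K$. With $\ell_i=\prod_{j=1}^i(\theta-\theta^{q^j})$, the \emph{Carlitz multiple polylogarithms} \cite{chang} are the series
\[
\Li_{n_1,\dots,n_r}(\alpha_1,\dots,\alpha_r)=\sum_{i_1>\dots>i_r\geq0}\frac{\alpha_1^{q^{i_1}}\cdots\alpha_r^{q^{i_r}}}{\ell_{i_1}^{n_1}\cdots\ell_{i_r}^{n_r}},\qquad |\alpha_j|<q^{n_jq/(q-1)}.
\]
The \emph{depth} is $r$ and the \emph{weight} is $n_1+\dots+n_r$. Let $\cZ$ be the $K$--span of $1$ and of all such values with $\alpha_j\in\Kb$. It contains the Carlitz period $\tpi$ and all of Thakur's multiple zeta values.

The problem is to find all algebraic relations among these numbers. In depth one it was solved by Papanikolas \cite{pap} in weight one, and by Chang and Yu \cite{cy} in any given weight. We solve it in all depths, in Theorems \ref{relations thm} and \ref{structure thm}. The answer has the shape that is conjectured for classical multiple polylogarithms \cite{gon}. In Theorem \ref{taylor thm} we solve the larger problem in which one allows all Taylor coefficients of the deformation series of Anderson and Thakur.

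The algebraic idea comes from Kuhn \cite{kuhn}. He shows that, in characteristic $p$, a quasi--shuffle Hopf algebra depends only on the Frobenius module of its letters, because maps of Frobenius modules can be lifted to maps of Hopf algebras. This lets us replace the arithmetic letters $(n,\alpha)$, whose products are complicated, by functions on a wedge of lines. The lines then give us control of the derivatives.

\subsection{Letters, words, and their values}

Let $\T$ be the Tate algebra over $\C_\infty$ in a variable $t$, let $\LL$ be its fraction field, and let $\|\cdot\|$ be the Gauss norm. The twist $y^{(i)}$ of $y\in\LL$ is obtained by raising coefficients to the power $q^i$. The field fixed by twisting is $E=\F_q(t)$ \cite[Lemma 3.3.2]{pap}. Let $R=E\cdot\Kb[t]$, the ring of rational functions over $\Kb$ whose finite poles are algebraic over $\F_q$. Put
\[
\Omega=(-\theta)^{-q/(q-1)}\prod_{i\geq1}\bigl(1-t/\theta^{q^i}\bigr),\qquad \tpi=1/\Omega(\theta).
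\]
Then $\Omega=(t-\theta^q)\Omega^{(1)}$. Having infinitely many zeros, $\Omega$ is transcendental over $\Kb(t)$.

\begin{defn}
Write $\wp\eta=\eta-\eta^{(1)}$. For $n\geq1$, let
\begin{align*}
B_n&=\{\beta\in\Omega^nR \mid \|\beta\|<1\},\\
M_n&=\{\eta\in(t-\theta)^n\Omega^nR \mid \|\wp\eta\|<1\},
\end{align*}
and let $P_n=B_n/\wp M_n$. Elements of $B_n$ are \emph{letters} of weight $n$.
\end{defn}

The sum $B=\bigoplus_nB_n$ is a graded $E$--algebra without unit. Let $\J(B)$ be its quasi--shuffle algebra (see \S\ref{qs sec}). It is spanned by words $w=[\beta_1|\dots|\beta_r]$, whose weight $|w|$ is the sum of the weights of their letters. We set
\[
\psi(w)=\sum_{i_1>\dots>i_r\geq0}\beta_1^{(i_1)}\cdots\beta_r^{(i_r)},\qquad L_w=\Omega^{-|w|}\psi(w),\qquad \Li(w)=L_w(\theta).
\]
If $\beta_j=\alpha_j\Omega^{n_j}$ with $\alpha_j\in\Kb$, then $\Li(w)=\Li_{n_1,\dots,n_r}(\alpha_1,\dots,\alpha_r)$. Letters of this form span $B$ over $E$. We identify $E$ with $K$ by $t\mapsto\theta$ when passing to values.

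For each $n$ prime to $p$, choose elements of $B_n$ that map to a basis of $P_n$. Let $X_0$ be the set of all chosen elements, with any total order. Let
\[
X=\{x^{p^j}\mid x\in X_0,\ j\geq0\},
\]
ordered first by $j$ and then by $x$. We will see that $X$ maps to a basis of $P=\bigoplus_nP_n$.

\subsection{Which relations hold?}

Given $\eta\in M_n$ and words $u,v$, let
\[
r(u,\eta,v)=[u|\wp\eta|v]+[u\diamond\eta|v]-[u|\eta^{(1)}\diamond v].
\]
Here $u\diamond\eta$ is $u$ with its last letter multiplied by $\eta$, and $\eta^{(1)}\diamond v$ is $v$ with its first letter multiplied by $\eta^{(1)}$. The second term is omitted if $u$ is empty, and the third if $v$ is empty. Let $\delta(u)$ be $1$ if $u$ is empty and $0$ otherwise. By Lemma \ref{telescope lem}, $\eta_\infty=\lim_i\eta^{(i)}$ exists in $E$, and
\begin{equation}\label{value relation}
\Li\bigl(r(u,\eta,v)\bigr)+\delta(u)\,\eta_\infty(\theta)\,\tpi^n\Li(v)=0.
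\end{equation}

\begin{thm}\label{relations thm}
Let $\varpi$ be a variable. Then $\varpi\mapsto\tpi$ and $w\mapsto\Li(w)$ define a surjective algebra map $K[\varpi]\otimes_E\J(B)\ra\cZ$, with the following properties.

\smallskip
\noindent{\bf (a)} Its kernel is spanned over $K[\varpi]$ by the elements $r(u,\eta,v)+\delta(u)\eta_\infty(\theta)\varpi^nv$.

\smallskip
\noindent{\bf (b)} The values $\Li(w)$, for $w$ a word in $X$, form a basis of $\cZ$ over $K[\tpi]$. They are linearly independent over $\Kb[\tpi]$.
\end{thm}

Any polynomial relation over $\Kb$ becomes linear when the products are expanded. So the theorem accounts for all algebraic relations.

Let $A$ be the $\F_p$--algebra with basis $x_i^m$, for $i,m\geq1$, where $x_i$ has weight one and $x_ix_j=0$ for $i\neq j$. It is the ideal of the origin in a wedge of countably many affine lines.

\begin{thm}\label{structure thm}
{\bf (a)} Deconcatenation of words makes $\cZ/\tpi\cZ$ a graded Hopf algebra.

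\smallskip
\noindent{\bf (b)} There is an isomorphism of graded algebras $K[\tpi]\otimes_{\F_p}\J(A)\simeq\cZ$ that induces an isomorphism of Hopf algebras $K\otimes_{\F_p}\J(A)\simeq\cZ/\tpi\cZ$.
\end{thm}

\subsection{Generators and their Taylor coefficients}

Define the hyperderivatives of $y\in\LL$ by $y(t+\eps)=\sum_j(\partial^jy)\eps^j$. Write $l^{\circ m}$ for the concatenation of $m$ copies of a word $l$. Let
\[
\cG=\{\,l^{\circ p^j}\mid j\geq0,\ l\text{ a Lyndon word in }X\text{ with some letter in }X_0\,\}.
\]

\begin{thm}\label{taylor thm}
{\bf (a)} The numbers $\partial^j\Omega(\theta)$ and $\partial^jL_w(\theta)$, for $j\geq0$ and $w\in\cG$, are algebraically independent over $\Kb$.

\smallskip
\noindent{\bf (b)} For every word $w$ in $B$, every Taylor coefficient $\partial^jL_w(\theta)$ is a polynomial over $\Kb$ in these numbers and $\tpi$.

\smallskip
\noindent{\bf (c)} $\cZ$ is the polynomial algebra over $K$ on $\tpi$ and the $\Li(w)$ with $w\in\cG$.
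\end{thm}

The next statement does not mention $P$. It says that linear independence in depth one forces algebraic independence in all depths.

\begin{cor}\label{concrete cor}
Let $Y$ be a totally ordered set of letters with weights prime to $p$. Suppose that, for each $n$, the number $\tpi^n$ and the values $\Li([\beta])$ with $\beta\in Y\cap B_n$ are linearly independent over $K$. Then the numbers
\[
\partial^j\Omega(\theta),\quad \partial^jL_{l^{\circ p^a}}(\theta)\qquad(j,a\geq0,\ l\text{ a Lyndon word in }Y)
\]
are algebraically independent over $\Kb$. The values $\Li(w)$ of all words in $Y$ are linearly independent over $\Kb[\tpi]$.
\end{cor}

\begin{rem}
We compare this with earlier work. Chang \cite{chang} showed that linear relations among these values respect the weight and descend from $\Kb$ to $K$. In higher depth, Mishiba \cite{mishiba} proved algebraic independence for the consecutive subwords of one word whose letters are suitably independent. Derivatives were treated by Maurischat \cite{mau} for $\Omega$, by Namoijam \cite{nam} for periods and logarithms of Drinfeld modules, and by Matsuzuki \cite{mat} for certain Anderson--Thakur series. The consecutive subwords of an increasing word are Lyndon words, so families of Mishiba's type are a small part of $\cG$.

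More is known for the subalgebra of multiple zeta values. Its linear relations were found in \cite{ccm,iklnp}, following \cite{todd,nd}. Lai \cite{lai} has recently shown that it is polynomial, and Tsui \cite{tsui} has constructed a coaction on it. These results concern the single point $(1,\dots,1)$, and we neither use nor reprove them. The identities \eqref{value relation} are modeled on the binary relations of Todd \cite{todd}.
\end{rem}

\subsection{A cautionary example}

\begin{ex}\label{caution ex}
Let $x\in X_0$. The series $L_{[x^p]}=L_{[x]}^p$ is transcendental, but its first derivative is zero. So algebraic independence does not in general pass to derivatives. Also, the word $[x]^{\circ p}$ is not Lyndon, yet its value is algebraically independent of the values of all Lyndon words.

There is a related difficulty with groups. On Witt vectors of length two over $\F_p[[\eps]]$, the map
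\[
(a_0,a_1)\mapsto a_0^{p-1}\,da_0+da_1
\]
is additive. So a group of arcs can have additive characters that do not come from additive characters of the original group. Each of these is a possible source of relations among derivatives.
\end{ex}

\subsection{Arcs and splittings}

The following theorem disposes of such characters. Let $U=\Spec\J(A)$, a group scheme over $\F_p$ on which $\mathbb G_m$ acts through the weights. For a commutative $\F_p$--algebra $S$, let
\[
\Lambda(S)=1+\eps S[[\eps]],\qquad \bG(S)=U(S[[\eps]])\rtimes\Lambda(S).
\]
Reduction modulo $\eps$ and projection give homomorphisms $\bG\ra U$ and $\bG\ra\Lambda$.

\begin{thm}\label{arc thm}
Every homomorphism $\bG\ra\mathbb G_a$ is the sum of one that factors through $U$ and one that factors through $\Lambda$.
\end{thm}

The proof uses the lines in the wedge, and the algebra $B$ has no evident such lines. The link between the two is that $E\otimes A$ and $P$ are isomorphic as Frobenius modules. Kuhn's lifting principle turns this into a map of Hopf algebras $E\otimes\J(A)\ra\J(B)$, and we use that map to transport the series $\psi$ to $U$.

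\subsection{Organization of the rest of the paper}

Section \ref{background sec} collects what we need about quasi--shuffle algebras and difference equations, including the lifting property. Theorem \ref{arc thm} is proved in \S\ref{arc sec}. In \S\ref{function sec} we find the relations among the functions $L_w$. In \S\ref{proof sec} we add derivatives and set $t=\theta$, which proves Theorems \ref{relations thm}, \ref{structure thm}, and \ref{taylor thm}. Section \ref{example sec} has the proof of Corollary \ref{concrete cor} and some examples.

\section{Background material}\label{background sec}

\subsection{Quasi--shuffle algebras}\label{qs sec}

Let $k$ be a field of characteristic $p$, and let $D$ be a commutative $k$--algebra without unit, graded by positive weights. We use no signs. The Hopf algebra $\J(D)=\bigoplus_{r\geq0}D^{\otimes r}$ has deconcatenation as its coproduct, and its product is given by
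\[
[a|u]\cdot[b|v]=[a\,|\,u\cdot[b|v]]+[b\,|\,[a|u]\cdot v]+[ab\,|\,u\cdot v].
\]
We recall three standard facts \cite{nr}, \cite[\S\S5--6]{kuhn}. None of them needs $D$ to have finite type.

\smallskip
\noindent{\bf (Q1)} The space of primitives is $D$. The product of two words is their shuffle product plus shorter words.

\smallskip
\noindent{\bf (Q2)} The projection $\J(D)\ra k\oplus D$ is an algebra map. If $H$ is a connected graded commutative Hopf algebra, any graded algebra map $s:H\ra k\oplus D$ lifts to a Hopf algebra map $H\ra\J(D)$. Its component in $D^{\otimes r}$ is $s^{\otimes r}$ applied to the iterated reduced coproduct.

\smallskip
\noindent{\bf (Q3)} $[a_1|\dots|a_r]^p=[a_1^p|\dots|a_r^p]$.

\subsection{Lyndon words in characteristic $p$}

Let $Y_0$ be a totally ordered set. Let $Y$ consist of symbols $F^jy$ with $y\in Y_0$ and $j\geq0$, ordered first by $j$ and then by $y$. The map $F$ is order preserving, and we apply it to words letter by letter. Let $\cG(Y)$ be the set of words $l^{\circ p^j}$, with $l$ Lyndon and having a letter in $Y_0$.

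The next lemma is the argument Hazewinkel used for quasisymmetric functions \cite{haz}.

\begin{lem}\label{lyndon lem}
Let $S$ be a commutative $\F_p$--algebra, and $H$ a commutative $S$--algebra with a basis $\{e_w\}$ indexed by the words in $Y$, with $e_\emptyset=1$. Suppose that $e_w^p=e_{Fw}$, and that $e_ue_v$ is given by the shuffle product modulo shorter words. Then $H$ is polynomial over $S$ on the $e_w$ with $w\in\cG(Y)$.
\end{lem}

\begin{proof}
Write $w=l_1^{\circ m_1}\cdots l_s^{\circ m_s}$, with $l_1>\dots>l_s$ Lyndon. By Radford's theorem \cite[Theorem 6.1]{reu}, the integral shuffle product of $m_1$ copies of $l_1$, \dots, $m_s$ copies of $l_s$ is $(\prod m_i!)\,w$ plus lexicographically smaller words. Expand $m_i=\sum_jm_{ij}p^j$ in base $p$. Replacing a factor of a shuffle by a smaller word of the same length makes each term smaller. Hence the shuffle product of $m_{ij}$ copies of each $l_i^{\circ p^j}$ is $cw$ plus smaller words, where
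\[
c=\prod_im_i!\Big/\prod_{i,j}(p^j!)^{m_{ij}}.
\]
By Legendre's formula, $c$ is prime to $p$. There are finitely many words with given letters, so the monomials in the $e_{l^{\circ p^j}}$, with $l$ any Lyndon word and all exponents less than $p$, form a basis of $H$.

Each Lyndon word is uniquely $F^al_0$, with $l_0$ Lyndon and having a letter in $Y_0$. Then $e_{l^{\circ p^j}}$ is the $p^a$--th power of $e_{l_0^{\circ p^j}}$. Expanding exponents in base $p$ identifies our basis with the set of all monomials in the proposed generators.
\end{proof}

In particular, $\J(A)$ is polynomial. Here $Y_0=\{x_i^m\mid p\nmid m\}$, and the one--letter words $[y]$ with $y\in Y_0$ are among the generators.

\subsection{The lifting property}

Kuhn's lifting theorem \cite[\S1.7]{kuhn}, which builds on \cite{glm}, is stated for Hopf algebras of finite type over a perfect field. Neither hypothesis holds for $\J(B)$, so we prove the case that we need, in dual form.

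\begin{prop}\label{lifting prop}
Let $f:k\otimes A\ra D$ be a graded linear map such that $f(a^p)=f(a)^p$ for all $a\in A$. Then there is a graded Hopf algebra map $\iota:k\otimes\J(A)\ra\J(D)$ with
\[
\iota[a_1|\dots|a_r]=[f(a_1)|\dots|f(a_r)]+(\text{shorter nonempty words}).
\]
\end{prop}

\begin{proof}
Define an algebra map $s:k\otimes\J(A)\ra k\oplus D$ by sending $[y]$ to $f(y)$ for $y\in Y_0$, and the other polynomial generators to zero. By (Q3), $s[y^{p^j}]=f(y)^{p^j}=f(y^{p^j})$. So $s$ agrees with $f$ on all one--letter words. Now apply (Q2).
\end{proof}

\subsection{Difference equations}

The first result we need is a version of the classical Kolchin--Ostrowski argument. Compare \cite{ddms} for hyperlogarithms. We write $*$ for convolution.

\begin{lem}\label{difference lem}
Let $\cK\supset E$ be a subfield of $\LL$ that is stable under twisting, and let $C$ be a connected graded $E$--coalgebra. Let $\phi:C\ra\LL$ and $g:C\ra\cK$ be linear maps with $\phi(1)=g(1)=1$ and $\phi=\phi^{(1)}*g$. Suppose that $g(c)\notin\wp\cK$ for every nonzero primitive $c$. Then $\phi$ induces an injection $\cK\otimes_EC\ra\LL$.
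\end{lem}

\begin{proof}
Let $C_{(s)}$ be the coradical filtration. The iterated reduced coproduct embeds $C_{(s)}/C_{(s-1)}$ in the $s$--th tensor power of the primitives. Let $\bar g$ be the convolution inverse of $g$, and define an operator on $\cK\otimes C$ by
\[
\sigma(a\otimes c)=\sum a^{(1)}\bar g(c'')\otimes c',\qquad\text{where }\Delta c=\sum c'\otimes c''.
\]
Since $\phi^{(1)}=\phi*\bar g$, the kernel $N$ of our map is stable under $\sigma$. The operator $\sigma$ preserves the filtration, and acts on its quotients by twisting coefficients.

Suppose $N\neq0$, and let $s\geq1$ be least such that $N$ meets $\cK\otimes C_{(s)}$ nontrivially. Fix an $E$--basis of $C_{(s)}/C_{(s-1)}$. Choose a nonzero $\nu$ in this intersection with the fewest nonzero coordinates in that basis, and scale it so that one coordinate is $1$. Then $\sigma\nu-\nu$ has fewer nonzero coordinates, so it is zero. In particular, the coordinates of $\nu$ lie in $E$.

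If $\mu$ is a linear form on $C$ with $\mu(1)=0$, the operator $c\mapsto\sum\mu(c')c''$ commutes with $\sigma$. It lowers the filtration by one, and acts on the quotients by contracting the first tensor factor. Applying $s-1$ suitable such operators to $\nu$, we get a $\sigma$--invariant element $c+y$, with $c$ a nonzero primitive and $y\in\cK$. But $\sigma(c+y)=c-g(c)+y^{(1)}$. So $g(c)=\wp(-y)$, a contradiction.
\end{proof}

The second result is our only input from transcendence theory.

\begin{thm}[{\cite[Theorem 3.1.1 and Proposition 3.1.3]{abp}}]\label{abp thm}
Let $\Phi$ be a square matrix over $\Kb[t]$ with $\det\Phi=c(t-\theta)^s$, $c\in\Kb^\times$. Let $\mathbf y$ be a column vector over $\T$ with $\mathbf y^{(-1)}=\Phi\mathbf y$. Then $\mathbf y$ is entire. Moreover, every row vector $\mathbf a$ over $\Kb$ with $\mathbf a\,\mathbf y(\theta)=0$ is the value at $\theta$ of a row vector $\mathbf b$ over $\Kb[t]$ with $\mathbf b\,\mathbf y=0$.
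\end{thm}

\section{Lines in $U$, and the proof of Theorem \ref{arc thm}}\label{arc sec}

Throughout this section we work over $\kappa=\bar\F_p$, and $H=\kappa\otimes\J(A)$.

\subsection{Products of lines}

The $i$--th line in the wedge gives a curve $c_i:\mathbb A^1\ra U$. The point $c_i(z)$ sends $[x_i^m]$ to $z^m$, and every other nonempty basis word to zero. The weight action satisfies $\lambda\cdot c_i(z)=c_i(\lambda z)$. For a sequence $\bi=(i_1,\dots,i_N)$, let
\[
\rho_\bi:\mathbb A^N\ra U,\qquad \rho_\bi(z_1,\dots,z_N)=c_{i_1}(z_1)\cdots c_{i_N}(z_N).
\]

\begin{lem}\label{detect lem}
Let $h\in H$.

\smallskip
\noindent{\bf (a)} If $\rho_\bi^*h=0$ for all $\bi$, then $h=0$.

\smallskip
\noindent{\bf (b)} If $d(\rho_\bi^*h)=0$ for all $\bi$, then $h$ is a $p$--th power.
\end{lem}

\begin{proof}
The coefficient of the word $[x_{i_1}^{m_1}|\dots|x_{i_N}^{m_N}]$ in $h$ is the coefficient of $z_1^{m_1}\cdots z_N^{m_N}$ in $\rho_\bi^*h$. This gives (a). In case (b), it shows that every exponent $m_a$ occurring in $h$ is divisible by $p$, and (Q3) applies.
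\end{proof}

\subsection{The lines generate separably}

Fix $b\geq1$. Let $H'\subset H$ be generated by the words of weight at most $b$ that involve only $x_1,\dots,x_b$. It is a Hopf subalgebra. By Lemma \ref{lyndon lem}, it is polynomial on finitely many of the polynomial generators of $H$. So $U'=\Spec H'$ is a smooth quotient group of $U$, isomorphic as a variety to an affine space. We regard the $\rho_\bi$ as maps to $U'$.

\begin{lem}\label{forms lem}
If $\omega$ is a $1$--form on $U'$ with $\rho_\bi^*\omega=0$ for all $\bi$, then $\omega=0$.
\end{lem}

\begin{proof}
Such forms make up a graded subspace $N$ of the module $\Omega^1$ of $1$--forms on $U'$, and all weights in $\Omega^1$ are positive. Suppose $N\neq0$, and let $\omega\in N$ be nonzero and homogeneous of least weight.

Let $m:U'\times U'\ra U'$ be the multiplication. The form
\[
m^*\omega\in(\Omega^1\otimes H')\oplus(H'\otimes\Omega^1)
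\]
pulls back to zero along every $\rho_\bi\times\rho_\bj$, because the composite of this map with $m$ is again some $\rho$. By Lemma \ref{detect lem}(a), $m^*\omega$ lies in $(N\otimes H')\oplus(H'\otimes N)$. The minimality of the weight now gives
\[
m^*\omega=\mathrm{pr}_1^*\omega+\mathrm{pr}_2^*\omega.
\]
The same identity holds for $d\omega$. Restricting it to $\{\gamma\}\times U'$ shows that $d\omega$ is left invariant. Evaluating it at the identity on the tangent vectors $(\xi,0)$ and $(0,\xi')$ shows that $d\omega(\xi,\xi')=0$. Thus $\omega$ is closed.

We may therefore apply the Cartier operator $\mathcal C$ \cite[\S7]{katz}. It commutes with pullback, so $\mathcal C\omega\in N$. It divides weights by $p$, so $\mathcal C\omega=0$ by minimality. Hence $\omega=dh$ for some $h\in H'$. By Lemma \ref{detect lem}(b), $h$ is a $p$--th power in $H$. Since $H$ is polynomial over $H'$, it is a $p$--th power in $H'$. So $\omega=0$, a contradiction.
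\end{proof}

\begin{prop}\label{smooth prop}
Some $\rho_\bi:\mathbb A^N\ra U'$ is smooth on a dense open set.
\end{prop}

\begin{proof}
For $z\in\kappa^N$, let $V_{\bi,z}\subset\Lie U'$ be the image of the differential of $\rho_\bi$ at $z$, moved to the identity by left translation. These spaces span $\Lie U'$. Otherwise a nonzero left invariant form would vanish on all of them, contrary to Lemma \ref{forms lem}.

Choose $V=V_{\bi,z}$ of the largest possible dimension, and put $\gamma=\rho_\bi(z)$. The space attached to the concatenation of $(\bj,z')$ and $(\bi,z)$ is
\[
\Ad(\gamma)^{-1}V_{\bj,z'}+V.
\]
By maximality it equals $V$. So $\Ad(\gamma)V$ contains every $V_{\bj,z'}$, and hence $V=\Lie U'$. Thus $\rho_\bi$ is smooth at $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arc thm}]
The coordinate ring of $\bG$ is polynomial, so we may argue with $\kappa$--points. Let $\chi:\bG\ra\mathbb G_a$ be a homomorphism. For $\gamma\in U(\kappa[[\eps]])$, let $\gamma(0)$ be its reduction modulo $\eps$, viewed as a constant arc, and put
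\[
\chi'(\gamma)=\chi(\gamma)-\chi(\gamma(0)).
\]
It suffices to show that $\chi'=0$. This is a homomorphism, it vanishes on constant arcs, and it is invariant under $\Lambda(\kappa)$ because $\mathbb G_a$ is commutative. It involves only finitely many generators of $H$, so it descends to $U'(\kappa[[\eps]])$ when $b$ is large.

If $\tilde z\in\kappa[[\eps]]$ has constant term $z\neq0$, then $c_i(\tilde z)=(\tilde z/z)\cdot c_i(z)$. Therefore $\chi'(c_i(\tilde z))=0$.

By Proposition \ref{smooth prop}, some $\rho_\bi$ is smooth at a point $z$ with no zero coordinate. By Hensel's lemma, every arc in $U'$ centered at $\rho_\bi(z)$ is $\rho_\bi(\tilde z)$ for an arc $\tilde z$ centered at $z$. So $\chi'$ vanishes on all these arcs. Every arc is a constant arc times one of these, and so $\chi'=0$.
\end{proof}

\section{Relations among the functions $L_w$}\label{function sec}

\subsection{Convergence and telescoping}

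Let $\beta=\Omega^nQ\in B_n$ with $Q\in\Kb[t]$. On a disc of radius $\tau\geq1$, the norm of $\beta^{(i)}$ is at most $\tau^{\deg Q}\|\beta\|^{q^i}$ for large $i$. So for words in such letters, the series $\psi(w)$ converges uniformly on every disc. In general, $\psi(w)$ is an entire function divided by an element of $\F_q[t]$. In particular, $L_w$ is regular at $\theta$, and it may be evaluated there term by term.

Let $g:\J(B)\ra\Kb(t)[\Omega]$ be the algebra map with $g[\beta]=\beta$ that kills all words of length at least two. Then $\psi$ is the limit of $g^{(i)}*\dots*g^{(1)}*g$. So $\psi$ is an algebra map, and
\begin{equation}\label{psi equation}
\psi=\psi^{(1)}*g.
\end{equation}
The maps $w\mapsto L_w$ and $w\mapsto\Li(w)$ are therefore algebra maps as well.

\begin{lem}\label{telescope lem}
Let $\eta=(t-\theta)^n\Omega^nh\in M_n$. Then $\|\eta\|\leq1$, so $r(u,\eta,v)$ is defined. The limit $\eta_\infty$ exists in $E$, and
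\[
L_{r(u,\eta,v)}=\delta(v)\,(t-\theta)^nh\,L_u-\delta(u)\,\eta_\infty\,\Omega^{-n}L_v.
\]
\end{lem}

\begin{proof}
Note that $\eta^{(1)}=\Omega^nh^{(1)}$. If $\|\eta\|>1$, then $\|\wp\eta\|=\|\eta\|^q>1$, which is excluded. The sequence $\eta^{(i)}=\eta-\sum_{j<i}(\wp\eta)^{(j)}$ converges, and its limit is fixed by twisting.

In the series $\psi[u|\wp\eta|v]$, sum first over the index $j$ of the letter $\wp\eta$. If its neighbors have indices $i>i'$, then
\[
\sum_{i>j>i'}(\wp\eta)^{(j)}=\eta^{(i'+1)}-\eta^{(i)}.
\]
This also holds when $i=i'+1$. If $v$ is empty, the first term on the right is $\eta$. If $u$ is empty, the second is $\eta_\infty$. Hence
\[
\psi(r(u,\eta,v))=\delta(v)\,\eta\,\psi(u)-\delta(u)\,\eta_\infty\psi(v).
\]
Dividing by $\Omega^{|u|+n+|v|}$ gives the formula.
\end{proof}

Setting $t=\theta$ gives \eqref{value relation}.

\subsection{The Frobenius module $P$}

\begin{lem}\label{frobenius lem}
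{\bf (a)} The $p$--th power map carries an $E$--basis of $P_n$ to an $E$--basis of $P_{pn}$.

\smallskip
\noindent{\bf (b)} The letters $\Omega^n/\wp_0$, where $\wp_0$ runs over the monic irreducible polynomials in $\F_q[\theta]$, are linearly independent in $P_n$. Hence $P_n$ has countably infinite dimension.
\end{lem}

\begin{proof}
(a) Since $\Kb$ is perfect, each element of $\Omega^{pn}R$ is uniquely of the form $\sum_{i<p}t^i\beta_i^p$ with $\beta_i\in\Omega^nR$. Its norm is $\max_i\|\beta_i\|^p$. The same holds with $(t-\theta)\Omega$ in place of $\Omega$, and these decompositions commute with $\wp$. So $B_{pn}=\bigoplus_{i<p}t^iB_n^p$ and $M_{pn}=\bigoplus_{i<p}t^iM_n^p$, compatibly with $\wp$. As $E=\bigoplus_{i<p}t^iE^p$, the claim follows.

(b) After clearing denominators, a nontrivial relation would read
\[
\sum_{\wp_0}a_{\wp_0}(t)/\wp_0=(t-\theta)^nh-h^{(1)},\qquad a_{\wp_0}\in\F_q[t],\ h\in\Kb[t].
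\]
Solving for the coefficients of $h$ from the top down shows that $h\in K[t]$. Take the Gauss valuation $\mathrm{ord}$ at a prime $\wp_0$ with $a_{\wp_0}\neq0$. The left side has valuation $-1$. The right side has valuation at least $0$ if $\mathrm{ord}\,h\geq0$, and valuation $q\,\mathrm{ord}\,h\leq-2$ otherwise. This is a contradiction. Finally, $R$ is countable.
\end{proof}

It follows that $X$ maps to a basis of $P$. Writing $\tilde P$ for the span of $X$, we have $B=\tilde P\oplus\bigoplus_n\wp M_n$. It also follows that there is a weight preserving bijection $\{x_i^m\mid p\nmid m\}\ra X_0$. This extends to a linear isomorphism $E\otimes A\ra\tilde P$ that commutes with $p$--th powers on $A$. From Proposition \ref{lifting prop} we get a Hopf algebra map
\[
\iota:E\otimes\J(A)\ra\J(B),
\]
which we fix from now on.

\subsection{Linear independence}

Let $\cK=\Kb(t)(\Omega)$.

\begin{lem}\label{coboundary lem}
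Suppose that a finite sum $\beta_0+\beta_1+\cdots$ lies in $\wp\cK$, where $\beta_n\in B_n$ for $n\geq1$, and $\beta_0$ is an $E$--linear combination of the functions $(t-\theta^q)^{-m}$, $m\geq1$. Then $\beta_0=0$, and $\beta_n\in\wp M_n$ for all $n\geq1$.
\end{lem}

\begin{proof}
Embed $\cK$ in the field of formal Laurent series $\Kb(t)((\Omega))$. Twisting extends to this field and preserves each line $\Kb(t)\Omega^n$. So $\beta_n=\wp(y_n\Omega^n)$ with $y_n\in\Kb(t)$. In what follows, we consider only poles that are transcendental over $\F_q$.

Let $n\geq1$, and write $y_n=(t-\theta)^nh$. Then $(t-\theta)^nh-h^{(1)}\in R$. So every pole of $h^{(1)}$ is a pole of $h$. The finite set of poles of $h$ is thus stable under $q$--th powers, and must be empty. Hence $h\in R$ and $y_n\Omega^n\in M_n$.

Now let $n=0$. Suppose $y_0$ has a pole. Then there is a maximal string $\alpha,\alpha^q,\dots,\alpha^{q^k}$ of its poles, and $\wp y_0$ has poles at both $\alpha$ and $\alpha^{q^{k+1}}$. But $\beta_0$ has at most the one pole $\theta^q$. So $y_0$ has no poles. Then $\beta_0$ has none either, which forces $\beta_0=0$.
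\end{proof}

Let $\cO$ be the local ring of $\Kb[t]$ at $t=\theta$. Let $S=\cO[\Omega^{-1}]$, and let $\cR_0$ be the $S$--span of all the $L_w$.

\begin{prop}\label{function prop}
{\bf (a)} The $L_w$, for $w$ a word in $X$, form an $S$--basis of $\cR_0$. They are linearly independent over $\cK$.

\smallskip
\noindent{\bf (b)} $\cR_0$ is polynomial over $S$ on the $L_w$ with $w\in\cG$.

\smallskip
\noindent{\bf (c)} The map $S\otimes_{\F_p}\J(A)\ra\cR_0$, $h\mapsto L_{\iota h}$, is an isomorphism.
\end{prop}

\begin{proof}
Expand the letters of a word $w$ of length $r$ according to $B=\tilde P\oplus\bigoplus_n\wp M_n$. By Lemma \ref{telescope lem}, a term with a letter $\wp\eta$ contributes an $S$--linear combination of series of shorter words. By induction on $r$,
\begin{equation}\label{rewriting}
L_w\in L_{\bar w}+\sum S\cdot L_{w'},
\end{equation}
where $\bar w$ is the projection of $w$ to $\tilde P^{\otimes r}$, and $w'$ runs over the words in $X$ of length less than $r$. So the series in (a) span $\cR_0$.

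The words in $X$ span a subcoalgebra of $\J(B)$ whose space of primitives is $\tilde P$. By \eqref{psi equation} and Lemma \ref{coboundary lem}, Lemma \ref{difference lem} applies to this subcoalgebra. This proves (a).

By (Q1), (Q3), and \eqref{rewriting}, this basis satisfies the hypotheses of Lemma \ref{lyndon lem}, which gives (b). By Proposition \ref{lifting prop} and \eqref{rewriting}, the map in (c) is unitriangular with respect to the lengths of words.
\end{proof}

\section{Proofs of Theorems \ref{relations thm}, \ref{structure thm}, and \ref{taylor thm}}\label{proof sec}

\subsection{Adding derivatives}

Let $T:\LL\ra\LL[[\eps]]$ be the ring map $y(t)\mapsto y(t+\eps)$. It commutes with twisting.

\begin{prop}\label{derivative prop}
The functions $\partial^j\Omega$ and $\partial^jL_w$, for $j\geq0$ and $w\in\cG$, are algebraically independent over $\Kb(t)$.
\end{prop}

\begin{proof}
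The algebra maps $\psi\iota$ and $g\iota$ define points $\Psi$ and $\Gamma$ of $U(\LL)$. Since $\iota$ is a Hopf algebra map, \eqref{psi equation} gives $\Psi=\Psi^{(1)}\Gamma$. Since $\iota$ is graded, $\Gamma=\Omega\cdot\Gamma_0$ with $\Gamma_0\in U(R)$, where the dot is the weight action.

The group law of $\bG$ is $(\gamma,\lambda)(\gamma',\lambda')=(\gamma(\lambda\cdot\gamma'),\lambda\lambda')$. Put $\mu=1+\eps/(t-\theta^q)$, and
\[
\Psi_\infty=(T\Psi,\ T\Omega/\Omega)\in\bG(\LL),\qquad
\Gamma_\infty=\bigl((\Omega\mu)\cdot T\Gamma_0,\ \mu\bigr)\in\bG(\cK).
\]
From $\Omega=(t-\theta^q)\Omega^{(1)}$ we get $(T\Omega/\Omega)^{(1)}\mu=T\Omega/\Omega$. It follows that
\[
\Psi_\infty=\Psi_\infty^{(1)}\,\Gamma_\infty.
\]
The images of $\Gamma_\infty$ in $U$ and $\Lambda$ are $\Gamma$ and $\mu$.

Let $C$ be the coordinate ring of $\bG$ over $E$. It is a connected graded Hopf algebra, graded by weight plus order in $\eps$. By Theorem \ref{arc thm}, its primitives are sums of primitives from $U$ and from $\Lambda$.
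\begin{itemize}
\item The primitives from $U$ form $E\otimes A$. Evaluation at $\Gamma_\infty$ maps this space isomorphically onto $\tilde P$.
\item The coordinate ring of $\Lambda$ is the Hopf algebra of symmetric functions, whose primitives are spanned by the power sums. The $m$--th power sum takes the value $\pm(t-\theta^q)^{-m}$ at $\Gamma_\infty$.
\end{itemize}
By Lemma \ref{coboundary lem}, no nonzero primitive takes a value in $\wp\cK$. So Lemma \ref{difference lem} shows that evaluation at $\Psi_\infty$ is injective on $\cK\otimes_EC$.

Let $y$ run over the polynomial generators of $\J(A)$. We have shown that the functions $\partial^j\Omega/\Omega$ with $j\geq1$, and $\partial^j\Psi(y)$ with $j\geq0$, are algebraically independent over $\cK$.

It remains to change generators. Let $S'=\Kb(t)[\Omega^{\pm1}]$, and let $\cK'$ be the field generated over $\Kb(t)$ by all the $\partial^j\Omega$. By Proposition \ref{function prop}, the ring $S'\cR_0$ is polynomial over $S'$ on the $\Psi(y)$, and also on the $L_w$ with $w\in\cG$. To a $\cK'$--algebra $D$, assign the set of ring maps $S'\cR_0\ra D[[\eps]]$ that agree with $T$ on $S'$. For either set of generators, this functor is represented by the polynomial ring over $\cK'$ on the coefficients of their images. The map $T$ itself corresponds to a homomorphism from the representing ring to $\LL$. We have shown it to be injective using the first set of generators. Read in terms of the second set, this is the assertion of the proposition.
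\end{proof}

\subsection{Setting $t=\theta$}

Let $\cR\subset\LL$ be the $\cO$--algebra generated by $\Omega^{-1}$, all $\partial^j\Omega$, and all $\partial^jL_w$, with $w$ any word in $B$.

\begin{lem}\label{special lem}
The kernel of evaluation $\cR\ra\C_\infty$ at $t=\theta$ is $(t-\theta)\cR$.
\end{lem}

\begin{proof}
Call a vector \emph{admissible} if its entries lie in $\T\cap\cR$ and it satisfies an equation as in Theorem \ref{abp thm}. The vectors $(1)$ and $(\Omega)$ are admissible.

Let $w$ have letters $\Omega^{n_s}Q_s$ with $Q_s\in\Kb[t]$, for $1\leq s\leq r$. Let $w_s$ be its prefix of length $s$, let $d_s=|w|-|w_s|$, and let $y_s=\Omega^{d_s}\psi(w_s)$. By \eqref{psi equation},
\[
y_s^{(-1)}=(t-\theta)^{d_s}y_s+(t-\theta)^{d_{s-1}}Q_s^{(-1)}y_{s-1},
\]
where the last term is absent for $s=0$. So $\psi(w)$ is an entry of an admissible vector.

Direct sums and tensor products of admissible vectors are admissible. So is the prolongation $(\mathbf y,\partial^1\mathbf y,\dots,\partial^j\mathbf y)$ of an admissible $\mathbf y$, since its matrix is block triangular with $\Phi$ on the diagonal; this device is due to Maurischat \cite{mau}. Thus any $y\in\cR$, after multiplication by a power of $\Omega$ and a unit of $\cO$, has the form $\mathbf a\,\mathbf y$, with $\mathbf y$ admissible and $\mathbf a$ a row vector over $\Kb[t]$.

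If $y(\theta)=0$, Theorem \ref{abp thm} provides $\mathbf b$ with $\mathbf b(\theta)=\mathbf a(\theta)$ and $\mathbf b\,\mathbf y=0$. Then $\mathbf a\,\mathbf y=(\mathbf a-\mathbf b)\mathbf y$ lies in $(t-\theta)\cR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{taylor thm}(a) and (b)]
By Proposition \ref{function prop}(b), each $L_w$ is a polynomial over $\cO[\Omega^{-1}]$ in the series indexed by $\cG$. Applying $T$ shows that $\cR$ is generated over $\cO[\Omega^{\pm1}]$ by the $\partial^j\Omega$ with $j\geq1$ and the $\partial^jL_w$ with $w\in\cG$. This gives (b). By Proposition \ref{derivative prop}, $\cR$ is a polynomial ring on these generators. By Lemma \ref{special lem}, its reduction modulo $t-\theta$ embeds in $\C_\infty$. This gives (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{relations thm} and Theorem \ref{taylor thm}(c)]
The image of $\J(B)$ under $\Li$ is $\cZ$, so $\cZ$ is an algebra. To see that it contains $\tpi$, let $\alpha^{q-1}=-\theta$ and $\eta=\alpha(t-\theta)\Omega$. Then $\wp\eta=t\alpha\Omega$, and $\|\wp\eta\|<1=\|\eta\|$. So $\eta\in M_1$ and $\eta_\infty\neq0$, and \eqref{value relation} reads $\theta\Li_1(\alpha)=-\eta_\infty(\theta)\tpi$.

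By Proposition \ref{function prop}(b) and Theorem \ref{taylor thm}(a), evaluation at $\theta$ is injective on $\cR_0/(t-\theta)\cR_0$. So Proposition \ref{function prop}(a) shows that the values of the words in $X$ are linearly independent over $\Kb[\tpi]$.

The elements listed in Theorem \ref{relations thm}(a) lie in the kernel, by \eqref{value relation}. Modulo these elements, the induction that proved \eqref{rewriting} writes any word $w$ as $\bar w$ plus a $K[\varpi]$--linear combination of shorter words in $X$. This proves both parts of Theorem \ref{relations thm}. Lemma \ref{lyndon lem}, with coefficient ring $K[\tpi]$, now gives Theorem \ref{taylor thm}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure thm}]
Let $I\subset\J(B)$ be the span of the elements $r(u,\eta,v)$. By Theorem \ref{relations thm}(a), $I$ is the kernel of the surjection $\J(B)\ra\cZ/\tpi\cZ$, so it is an ideal. Sorting the cuts of the three words in $r(u,\eta,v)$ by position gives
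\[
\Delta r(u,\eta,v)=\sum_{u=u'u''}u'\otimes r(u'',\eta,v)+\sum_{v=v'v''}r(u,\eta,v')\otimes v''.
\]
So $I$ is also a coideal, which proves (a).

The algebra map $K[\tpi]\otimes\J(A)\ra\cZ$, $h\mapsto\Li(\iota h)$, is unitriangular with respect to the basis in Theorem \ref{relations thm}(b). So it is an isomorphism. Modulo $\tpi$, it is the composite of the Hopf algebra maps $\iota$ and $\J(B)\ra\J(B)/I$.
\end{proof}

\section{Examples, applications, and related results}\label{example sec}

\subsection{From depth one to all depths}

\begin{proof}[Proof of Corollary \ref{concrete cor}]
Suppose an $E$--linear combination of the letters in $Y\cap B_n$ equals $\wp\eta$. By \eqref{value relation}, the same combination of their values lies in $K\tpi^n$. So $Y$ is linearly independent in $P$. We may therefore choose the ordered set $X_0$ to contain $Y$, and apply Theorems \ref{taylor thm}(a) and \ref{relations thm}(b).
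\end{proof}

The restriction on the weights loses little, as $\alpha\Omega^{pn}$ is the $p$--th power of the letter $\alpha^{1/p}\Omega^n$.

\begin{ex}
Order the pairs $(n,a)$, where $p\nmid n$ and $a\in\F_q[\theta]$ is monic and irreducible. By Lemma \ref{frobenius lem}(b), we may take $X_0$ to contain all the letters $\Omega^n/a$. So the numbers
\[
\Li_{n_1,\dots,n_r}(1/a_1,\dots,1/a_r)
\]
attached to all words in these pairs are linearly independent over $\Kb[\tpi]$. Those attached to Lyndon words are algebraically independent.
\end{ex}

\subsection{Anderson--Thakur series}

Anderson and Thakur \cite{at90,at09} constructed polynomials $H_{n-1}\in\F_q[\theta,t]$ such that $\Omega^nH_{n-1}\in B_n$, and such that
\[
\Li[\Omega^{n_1}H_{n_1-1}|\dots|\Omega^{n_r}H_{n_r-1}]
\]
is a nonzero $K$--multiple of the multiple zeta value $\zeta(n_1,\dots,n_r)$. Write $L_{n_1,\dots,n_r}$ for the corresponding series. Theorem \ref{taylor thm} expresses the Taylor coefficients of all these series in terms of independent generators. In particular, we have the following.

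\begin{cor}
Let $\mathbf n$ run over the Lyndon words in the positive integers divisible by neither $p$ nor $q-1$, together with their $p^a$--fold concatenations. Then the Taylor coefficients at $\theta$ of $\Omega$ and of all the $L_{\mathbf n}$ are algebraically independent over $\Kb$.
\end{cor}

\begin{proof}
If $q-1$ does not divide $n$, then $\zeta(n)$ is a nonzero element of $\F_q((1/\theta))$, while $\tpi^n$ does not lie in this field. So Corollary \ref{concrete cor} applies.
\end{proof}

\subsection{When can the depth be lowered?}

\begin{cor}
An element of positive weight in $\cZ/\tpi\cZ$ is a linear combination of values of depth at most $r$ if and only if its reduced coproduct into $r+1$ factors vanishes.
\end{cor}

\begin{proof}
By Theorem \ref{relations thm}(b), the tensor coalgebra on $\tilde P$ maps isomorphically onto $\cZ/\tpi\cZ$. In a tensor coalgebra, the stated condition picks out the span of the words of length at most $r$. Rewriting a word in terms of $X$ does not increase its length.
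\end{proof}

\subsection{An example: the relations of Carlitz and Thakur}

We end by recovering two known identities from \eqref{value relation}. Let $\eta=(t-\theta)^q\Omega^{q-1}$. Then $\wp\eta=(t^q-t)\Omega^{q-1}$ and $\eta_\infty=1$. With $u$ and $v$ empty, we get Carlitz's formula
\[
(\theta^q-\theta)\Li_{q-1}(1)+\tpi^{q-1}=0.
\]
With $u=[\Omega]$ and $v$ empty, we get
\[
(\theta^q-\theta)\Li_{1,q-1}(1,1)+\Li[(t-\theta)^q\Omega^q]=0.
\]
The element $\eta'=(t-\theta)^q\Omega^q$ of $M_q$ has $\wp\eta'=\eta'-\Omega^q$ and $\eta'_\infty=0$. So the last term equals $\Li_q(1)$, and we arrive at Thakur's fundamental relation
\[
\zeta(q)+(\theta^q-\theta)\,\zeta(1,q-1)=0.
\]

\end{document}
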